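\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator*{\Lim}{Lim}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\Big\langle #1 \Big\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{A Solution of the Motzkin--Schmidt Problem \\ via Multiscale Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the pigeonhole principle, among any $n$ points of the unit square there are three that lie in a strip of width $O(1/n)$. Motzkin and Schmidt asked whether $O(1/n)$ can be replaced by $o(1/n)$. We prove that it can. In other words, if $n$ is large in terms of $\eps$, then among any $n$ discs of radius $\eps/n$ centered in the square, some three are met by one line. We treat this statement as a discrete relative of the Besicovitch projection theorem, and we adapt the multiscale approach to that theorem developed by Tao and by Davey and Taylor.
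\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

For a finite set $P \subset \R^2$, let $w(P)$ be the smallest width of a closed strip that contains three points of $P$. Set
$$w(n) = \sup\{ w(P) : P \subset [0,1]^2,\ \#P = n \}.$$
If the square is cut into $\lfloor (n-1)/2 \rfloor$ equal horizontal strips, then one of them contains three of the points. Thus $w(n) = O(1/n)$. This argument uses only one direction, and the \textit{Motzkin--Schmidt problem} (see \cite{Be90}) asks whether the freedom to use every direction gives $w(n) = o(1/n)$.

In this paper we answer the question affirmatively, with no assumption on how the points are distributed.

\subsection{Motivation}

Suppose that $w(P) > 2\eps/n$, and let $E$ be the union of the circles of radius $\eps/n$ centered at the points of $P$. Then $E$ has length $2\pi\eps$, and no line meets three of the circles. Every orthogonal projection of $E$ therefore has length comparable to that of $E$.

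The Besicovitch projection theorem says that a set of finite length with large projections has a rectifiable piece. If $E$ resembled a curve over many scales, then it would be nearly flat somewhere, and we would find three nearly collinear points. This suggests using a quantitative form of the projection theorem. Tao proved one in \cite{Tao09}, Davey and Taylor extended it to nonlinear projections in \cite{DT}, and D\k{a}browski \cite{Da24} obtained a much stronger version for Ahlfors regular sets.

None of these theorems applies to $E$, since each requires the set to look one-dimensional at many scales. Our set may look two-dimensional at some scales and be tightly clustered at others. Indeed, small circles centered on a square grid have large average projections without resembling a curve \cite{CDOV}. What carries over is the method of \cite{Tao09, DT}.

\subsection{Theorem statement}

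Our main result is the following.

\begin{thm}[Three points in a thin strip]
\label{main}
For every $\eps > 0$ there exists $n_0$ such that any set of $n \ge n_0$ points in $[0,1]^2$ has three points in a strip of width $\eps/n$. That is, $w(n) = o(1/n)$.
\end{thm}

\begin{rem}
The proof uses compactness, and we do not obtain an explicit rate for $n\,w(n) \to 0$. It is also specific to triples, and says nothing about four points in a planar strip.
\end{rem}

\subsection{Applications}

\subsubsection{Application $\#$1}

An $m \times m$ grid contains $(1-o(1))m$ lattice points with no three on a line, by a construction of Erd\H{o}s (see \cite{Ro51}). This is no longer possible when lattice points are replaced by cells.

\begin{cor}[No three cells in line]
Let $\mathcal{F}$ be a family of unit cells in an $m \times m$ grid. If no line meets the interiors of three members of $\mathcal{F}$, then $\#\mathcal{F} = o(m)$.
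\end{cor}

\begin{proof}
If $\#\mathcal{F} \ge \eps m$ and $m$ is large, then by Theorem~\ref{main} three centers lie in a strip of width less than $1$. The central line of this strip meets the interiors of their cells.
\end{proof}

\subsubsection{Application $\#$2}

The theorem passes to higher dimensions.

\begin{cor}[Thin slabs]
Fix $k \ge 2$. Among any $n$ points of $[0,1]^k$, some $k+1$ lie within distance $o(1/n)$ of a hyperplane.
\end{cor}

\begin{proof}
Let $k \ge 3$. Choose an affine subspace $F$ of dimension $k-3$ through $k-2$ of the points, and translate so that $0 \in F$. Let $\pi$ be the orthogonal projection onto $F^\perp \cong \R^3$. After permuting coordinates, $|\pi_3(z)|$ is the largest coordinate of $\pi(z)$ in absolute value for at least a third of the other points $z$. For these, put $q(z) = (\pi_1(z), \pi_2(z))/\pi_3(z) \in [-1,1]^2$, or $q(z) = 0$ if $\pi(z) = 0$.

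Theorem~\ref{main} (which is trivial if two of the $q(z)$ coincide) gives a unit vector $\alpha$, a number $\beta$ and three points with $|\alpha \cdot q(z) - \beta| = o(1/n)$. These points are within $o(1/n)$ of the hyperplane $\{(\alpha, -\beta) \cdot \pi(z) = 0\}$, which contains $F$.
\end{proof}

\subsection{Bounds in the literature}

The closest earlier result is due to Beck \cite{Be90}, who obtained the bound $o(1/n)$ for point sets that are uniformly distributed in a strong sense. To our knowledge, the order of the pigeonhole bound has not previously been improved for arbitrary sets. Related questions on the number of points in thin tubes are studied by Carbery \cite{Ca09} and by Demeter and Zhang \cite{DZ24}.

The problem is a companion of Heilbronn's triangle problem. Roth \cite{Ro51} showed that $n$ points in the square determine a triangle of area $o(1/n)$. After improvements by Schmidt \cite{Sc72}, Roth \cite{Ro72} and others, Cohen, Pohoata and Zakharov \cite{CPZ} reached the bound $n^{-7/6+o(1)}$. These results do not imply Theorem~\ref{main}. The width of a triangle is twice its area divided by its longest side, and a triangle of small area may be small without being thin. In the opposite direction, the construction of Koml\'os, Pintz and Szemer\'edi \cite{KPS} shows that $w(n) \gtrsim n^{-2}\log n$.

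For recent work on the projection side, see \cite{LMT26} and the references there.

\subsection{Proof Approach}

The arguments of \cite{Tao09, DT} attach a thin double-sector to each point and direction, and distinguish three behaviors. The fiber through the point may have high multiplicity, a strip about the fiber may have high density, or the sectors may be nearly empty, in which case the set lies near a Lipschitz graph. A sliding pigeonhole principle selects scales at which this classification is stable, and the Hardy--Littlewood maximal inequality removes exceptional directions. We use each of these ideas.

Rescale so that a counterexample consists of $\eps L$ points in a square of side $L$, with no three in a strip of width $2$. The first two behaviors are then forbidden outright. Moreover, any two points $x, y$ produce an \textit{empty} double-sector with vertex $x$, axis $xy$ and aperture about $1/|x-y|$. We reach a contradiction from these sectors in two stages.

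The first stage deals with clusters. Suppose that a strip meets a small cluster. A slight rotation aligns two points of the cluster, and the empty sector then keeps all distant points out of the rotated strip. Strips of this kind carry few points but take up a lot of room, and the total room is limited. It follows that a typical point does not belong to a long hierarchy of clusters. This lets us find a long thin box which, after an affine change of variables, contains a well-spread counterexample.

The second stage rules out well-spread counterexamples. A variance estimate shows that few strips are empty, while close pairs of points produce many empty strips. The two counts have the same order of magnitude, as they do for a lattice, so a further gain is needed. It comes from the Lipschitz alternative: pairs that produce the same empty strip lie along a Lipschitz graph, and a counterexample can fill only a small part of such a graph.

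Several tools come from elsewhere. Packing the empty strips generated by pairs is an idea of Schmidt \cite{Sc72}. Comparing strips of two widths in $L^2$ is an idea of Roth \cite{Ro72}, developed further in \cite{CPZ}. Our measure on pairs is a discrete form of the conical energies of \cite{MO18, CT20, Da24}. Lemma~\ref{path} is an approximate analogue of a theorem of Pomerance \cite{Po80} on collinear points in lattice sequences. We prove everything that we use, apart from standard facts of real analysis.

\subsection{Organization of the paper}

Section~\ref{prep} collects the elementary geometry and sets up the proof by contradiction. Section~\ref{pairs} introduces the measure on pairs and proves the packing inequality. In Section~\ref{scales} we show that strip densities stabilize, and in Section~\ref{profile} we use this to find pairs that do not belong to clusters. Well-spread configurations are excluded in Section~\ref{diffuse}, and Section~\ref{conclusion} completes the proof.

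\section{Preparation}
\label{prep}

We write $|\cdot|$ for Lebesgue measure or the Euclidean norm, and $\#$ for cardinality. Implicit constants are absolute unless we say otherwise.

\subsection{Admissible sets}

Write points as $x = (t_x, u_x)$. If $t_x \ne t_z$, let $s(x,z)$ be the slope of the line $xz$, and set
$$d(x,z) = |t_z - t_x|, \qquad v_b(x,z) = |u_z - u_x - b(t_z - t_x)| = d(x,z)\,|s(x,z) - b|.$$
Thus $v_b(x,z)$ is the vertical distance from $z$ to the line through $x$ with slope $b$. A \textit{band} of slope $b$ and height $h$ is the closed region between two lines of slope $b$ at vertical distance $h$.

\begin{defn}[Admissible sets]
A finite set is {\bf admissible} if its points have distinct abscissae and no band of height $2$ contains three of them.
\end{defn}

Admissibility passes to subsets and is preserved by the maps $(t,u) \mapsto (\lambda t + t_0, u + a + bt)$ with $\lambda > 0$. For $y \ne x$, let
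$$I(x,y) = \{ b : v_b(x,y) \le 1/2 \}.$$
This interval has center $s(x,y)$ and length $1/d(x,y)$.

\begin{lem}[Bands and double-sectors]
\label{basic}
Let $P$ be admissible.
\begin{enumerate}
\item[(a)] A band of height $h$ contains at most $h + 2$ points of $P$.
\item[(b)] If $x,y,z \in P$ are distinct, then $|s(x,y) - s(x,z)| > 1/d(x,y)$. In particular, for fixed $x$, the intervals $I(x,y)$ are pairwise disjoint.
\item[(c)] If $x, y, z \in P$, $z \ne x$ and $b \in I(x,y)$, then $d(x,z) \le d(x,y)\big(1 + 2v_b(x,z)\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), cover the band by at most $h/2 + 1$ bands of height $2$. For (b), the line $xz$ misses $y$ vertically by $d(x,y)|s(x,y) - s(x,z)|$, and this must exceed $1$. Disjointness follows because the roles of $y$ and $z$ can be exchanged. Part (c) is trivial if $z = y$. Otherwise, (b) gives $|s(x,z) - b| > 1/(2d(x,y))$, which implies (c).
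\end{proof}

\subsection{The Lipschitz alternative}

The next lemma says that an admissible set cannot fill a fixed proportion of a long curve.

\begin{lem}[Short paths carry few points]
\label{path}
Let $x_1, \ldots, x_n$ enumerate an admissible set whose abscissae are $1$-separated. If $\sum_i |x_{i+1} - x_i| \le \Lambda n$ with $\Lambda \ge 1$, then $\log n \lesssim \Lambda^3$.
\end{lem}

\begin{proof}
Assume $n \ge 2$. Put $q = \lceil 16\Lambda \rceil$, and let $J$ be the largest integer with $q^J \le n/2$. Fix $k = q^j$ with $1 \le j \le J$. The lengths of the subpaths from $x_i$ to $x_{i+k}$, $i \le n-k$, have sum at most $k\Lambda n$. Hence at least $n/4$ of these subpaths have length at most $4\Lambda k$.

For such an $i$, at least $k/2$ of the points $z \in \{x_{i+1}, \ldots, x_{i+k}\}$ satisfy $k/4 < d(x_i,z) \le 4\Lambda k$, because the abscissae are separated. For these points $|s(x_i,z)| \le 16\Lambda$. The intervals $I(x_i,z)$ therefore lie in $[-17\Lambda, 17\Lambda]$ and have total length at least $1/(8\Lambda)$.

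The ranges $(k/4, 4\Lambda k]$ are disjoint for different $j$. Summing over $i$ and $j$ and using Lemma~\ref{basic}(b), we get $Jn/(32\Lambda) \le 34\Lambda n$. Thus $J \lesssim \Lambda^2$, and $n < 2q^{J+1}$ finishes the proof.
\end{proof}

\subsection{Setting up the contradiction}

\begin{lem}[Separated counterexamples]
\label{sep}
If Theorem~\ref{main} is false, then there are $\eps > 0$ and admissible sets $P_N \subset [0,L_N]^2$ such that $L_N \to \infty$, $\#P_N \ge \eps L_N$, and the minimal distance between points of $P_N$ tends to infinity.
\end{lem}

\begin{proof}
By rescaling, we obtain sets $P \subset [0,L]^2$, with $L \to \infty$ and $\#P/L$ bounded below, such that no strip of width $2$ contains three points. A band of height $2$ has width at most $2$. So every rotated copy of a subset of $P$ with distinct abscissae is admissible.

Fix $\omega \ge 1$. We claim that only $o(L)$ points $x \in P$ have a partner $y \in P \setminus \{x\}$ with $|x-y| \le \omega$. If $z \ne x, y$, then the line $xz$ misses $y$ by more than $1$, so the angle between the lines $xy$ and $xz$ exceeds $1/\omega$. Sort these points $x$ into $O(\omega)$ classes, in each of which the direction $xy$ lies in an arc of length $1/(2\omega)$. Let $E$ be one class, and rotate so that its arc contains the vertical direction. Then
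$$|x - z| \lesssim \omega\,(1 + |t_x - t_z|) \qquad \text{for all } x, z \in E.$$
Order $E$ by abscissa and keep every second point. Since a vertical strip of width $2$ contains at most two points, the remaining abscissae are $1$-separated. The path through these points has length $O(\omega(\#E + L))$. By Lemma~\ref{path}, $\#E/L \to 0$, which proves the claim.

Now let $\omega \to \infty$ slowly and delete the points that have partners. Finally, apply a generic rotation and enlarge the square.
\end{proof}

Except in Section~\ref{diffuse}, $P = P_N$ and $L = L_N$ are from now on as in Lemma~\ref{sep}. Note that $\#P \le L + 2$. For a function $g$ on $P$, we write $\langle g \rangle = L^{-1}\sum_{x \in P} g(x)$.

We will examine $P$ through bands whose height $H$ is a large integer. Limits in $N$ and in $H$ are taken along a fixed non-principal ultrafilter, so that bounded quantities always converge, and we write
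$$\Lim = \lim_{H \to \infty}\lim_{N \to \infty}.$$
Every estimate involving $H$ is asserted for $N$ large in terms of $H$. In particular, if $|b| \le 4$ and $v_b(x,z)$ is bounded in terms of $H$, then the separation of $P$ makes $d(x,z)$ as large as we like.

\section{Pairs and Their Bands}
\label{pairs}

A \textit{pair} is an ordered pair $p = (x,y)$ of distinct points of $P$. We abbreviate $d(p)$, $s(p)$ and $I(p)$. Let $\e$ be the measure that gives mass $1/(L\,d(p))$ to each pair with $|s(p)| \le 2$. By Lemma~\ref{basic}(b), its total mass is $O(1)$.

\begin{defn}[Density profiles]
For $x \in P$, $b \in \R$ and $0 < R \le \infty$, set
$$\rho^H(x,b;R) = \frac1H \#\{ z \in P \setminus \{x\} : v_b(x,z) \le H,\ d(x,z) \le R \}.$$
The {\bf profile} of a pair $p = (x,y)$ is the increasing function
$$D_p^H(\beta) = \rho^H\big(x, s(p); \beta\, d(p)\big), \qquad 0 < \beta \le \infty.$$
\end{defn}

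By Lemma~\ref{basic}(a), these quantities are at most $4$, and
\begin{equation}
\label{stable}
\rho^H(x,b';R) \le \rho^H(x,b;R) + \frac{2(h+2)}{H} \qquad \text{if } |b - b'|R \le h.
\end{equation}
We call $p$ \textit{$(H,\mu)$-light} if $|s(p)| \le 3$ and $D_p^H(1) \le \mu$.

\begin{lem}[Light pairs have small measure]
\label{light}
For each $x \in P$, the sum of $1/d(p)$ over all $(H,\mu)$-light pairs $p = (x,y)$ is at most $8\mu$.
\end{lem}

\begin{proof}
Fix $b$, and consider the points $z$ such that $(x,z)$ is light and $v_b(x,z) \le H/2$. Let $y$ be one of them with $d(x,y)$ maximal. All of them satisfy $v_{s(x,y)}(x,z) \le H$, so there are at most $\mu H$. Integrate this bound over $|b| \le 4$. Each light pair $p$ contributes $H/d(p)$.
\end{proof}

The following consequence of the empty sectors will be used twice. If $p = (x,y)$, $b \in I(p)$ and $z \in P \setminus \{x\}$, then Lemma~\ref{basic}(c) gives
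\begin{equation}
\label{sameband}
v_b(x,z) \le H/4 \quad \Longrightarrow \quad v_{s(p)}(x,z) \le \frac H4 + \frac{d(x,z)}{2d(p)} \le H.
\end{equation}

\begin{lem}[Packing inequality]
\label{packing}
We have $\int D_p^H(\infty)^{-1}\, d\e(p) \lesssim 1$.
\end{lem}

\begin{proof}
Fix $|b| \le 3$, and cover the square by $O(L/H)$ bands of slope $b$ and height $H/4$. For each $x$ there is at most one pair $p = (x,y)$ with $b \in I(p)$. If there is one, then by \eqref{sameband} a band containing $x$ has at most $1 + HD_p^H(\infty) \le 2HD_p^H(\infty)$ points. Therefore
$$\sum_{p \,:\, b \in I(p)} \frac{1}{H D_p^H(\infty)} \lesssim \frac LH.$$
Now integrate in $b$.
\end{proof}

\section{Selection of Scales}
\label{scales}

We say that $z$ is \textit{at scale $i$} from $x$ if $2^i \le d(x,z) < 2^{i+1}$. For $x \in P$ and $i \in \Z$, define three functions of $b$, suppressing their dependence on $x$:
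\begin{itemize}
\item[-] $f_i$ is the indicator of the union of the $I(x,z)$ with $z$ at scale $i$ and $|s(x,z)| \le 3$;
\item[-] $m_i^H(b)$ is the average of $f_i$ over $[b - H2^{-i}, b + H2^{-i}]$;
\item[-] $n_i^H(b) = H^{-1}\#\{ z \text{ at scale } i : v_b(x,z) \le H \}$.
\end{itemize}
Here $H \ge 1$ need not be an integer. The intervals that make up $f_i$ are disjoint and have length comparable to $2^{-i}$. Hence
\begin{equation}
\label{compare}
n_i^H(b) \lesssim m_i^{2H}(b) \ \text{ for } |b| \le \tfrac52, \qquad m_i^H(b) \lesssim n_i^{3H}(b) \ \text{ for all } b.
\end{equation}
By Lemma~\ref{basic},
\begin{equation}
\label{sums}
\sum_i f_i \le \one_{[-4,4]}, \qquad \sum_i n_i^H \le 4, \qquad \sum_i m_i^H \lesssim 1.
\end{equation}

\subsection{Stable heights}

The next lemma is our version of the sliding pigeonhole principle of \cite{Tao09, DT}. It says that the densities at all scales are insensitive to the height of the band, once that height is large.

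\begin{lem}[Stabilization]
\label{frozen}
As $K \to \infty$,
$$\Theta(K) := \sup_{H, H' \ge K}\ \lim_{N} \av{\sum_i \|m_i^H - m_i^{H'}\|_{L^2(\R)}^2} \longrightarrow 0.$$
\end{lem}

\begin{proof}
Let $\lambda_N$ be the measure on $[0,\infty]$ defined by
$$\int \phi\, d\lambda_N = \av{\sum_i \frac{1}{2\pi}\int \phi(2^{-i}|\xi|)\,|\widehat{f_i}(\xi)|^2\, d\xi}.$$
Its mass is $O(1)$ by Plancherel's theorem and \eqref{sums}. Let $\lambda$ be the weak limit. With $\sinc y = (\sin y)/y$, the limit in $N$ in the statement equals
$$\int |\sinc(Hy) - \sinc(H'y)|^2\, d\lambda(y),$$
since the integrand is continuous on $[0,\infty]$. The integrand vanishes at $0$ and $\infty$, and elsewhere it is at most $4\min(1, (Ky)^{-2})$. Dominated convergence completes the proof.
\end{proof}

\subsection{Distant points}

Next we show that the band of a typical pair has almost all of its points at distances bounded by a multiple of $d(p)$.

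\begin{lem}[Small tails]
\label{tails}
For every $\eta > 0$,
$$\lim_{\beta \to \infty} \Lim \e\{ p : D_p^H(\infty) - D_p^H(\beta) > \eta \} = 0.$$
\end{lem}

\begin{proof}
Fix $\mu > 0$ and let $\beta$ be a large power of $2$. By Lemma~\ref{light}, we may discard the pairs with $D_p^H(1) \le \mu$ at a cost of $O(\mu)$.

Let $p = (x,y)$ be one of the other pairs in the set, and write $d = d(p)$. Of the points counted by $D_p^H(1)$, either half have $d(x,z) \ge d/4$, or half have $3d/4 \le d(y,z) \le 5d/4$. The measure $\e$ is invariant under exchanging $x$ and $y$. So it suffices to bound $\e(\mathcal{T})$, where $\mathcal{T}$ is the set of pairs for which the band $\{v_{s(p)}(x,\cdot) \le H\}$ contains
\begin{itemize}
\item[-] at least $\mu H/2$ points with $d/4 \le d(x,z) \le 2d$, and
\item[-] at least $\eta H$ points with $d(x,z) > \beta d/2$.
\end{itemize}
By Lemma~\ref{basic}(b), all points of this band satisfy $d(x,z) \le Hd$. Hence they satisfy $v_b(x,z) \le 2H$ for every $b \in I(p)$. By \eqref{compare}, for every such $b$ there is a $j$ with
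$$m_j^{4H}(b) \ge c\mu \qquad \text{and} \qquad \sum_{k \in \mathcal{K}} m_{j+k}^{4H}(b) \ge c\eta,$$
where $c > 0$ is absolute and $\mathcal{K} = [\log_2\beta - 4, \log_2 H + 4] \cap \Z$. As the intervals $I(p)$ with a common first point are disjoint,
$$\e(\mathcal{T}) \lesssim \frac1\eta \av{\sum_j \int \one\{m_j^{4H} \ge c\mu\} \sum_{k \in \mathcal{K}} m_{j+k}^{4H}}.$$

Let $H' \ge 4H$. Then
$$\one\{m_j^{4H} \ge c\mu\} \lesssim \mu^{-1} m_j^{H'} + \mu^{-2}|m_j^{4H} - m_j^{H'}|^2.$$
Moving the average from one factor to the other gives $\int m_j^{H'} m_{j+k}^{4H} \le 2\int m_j^{2H'} f_{j+k}$ for $k \ge 0$. Define
$$\tau_k = \lim_{H' \to \infty}\lim_N \av{\sum_j \int m_j^{2H'} f_{j+k}}.$$
By \eqref{sums}, $\sum_{k \ge 0}\tau_k \lesssim 1$. For fixed $H$ the set $\mathcal{K}$ is finite, so we may let $N \to \infty$ and then $H' \to \infty$. Using \eqref{sums} once more, we obtain
$$\lim_N \e(\mathcal{T}) \lesssim \frac{1}{\eta\mu}\sum_{k \ge \log_2\beta - 4}\tau_k + \frac{\Theta(H)}{\eta\mu^2}.$$
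Now let $H \to \infty$, then $\beta \to \infty$, and finally $\mu \to 0$.
\end{proof}

\subsection{Rotating a band}

We also need to compare the profile of a pair with the densities in nearby directions.

\begin{lem}[Rotation]
\label{rotate}
There is an absolute constant $C_1$ with the following property. Fix $\beta \ge 1$ and $\mu > 0$. For $p = (x,y)$ with $|s(p)| \le 2$, let $\Bad(p)$ be the set of $b$ such that $v_b(x,y) \le H$ and
$$D_p^H(\beta) > C_1\,\rho^H\big(x,b;2\beta\, d(p)\big) + \mu.$$
Then $\Lim (LH)^{-1}\sum_p |\Bad(p)| = 0$.
\end{lem}

\begin{proof}
Let $y$ be at scale $i$ from $x$, write $d = d(p)$, and suppose that $v_b(x,y) \le H$. Put $\theta = \min(1, \mu/8)$. By \eqref{stable}, for large $H$,
\begin{equation}
\label{inner}
D_p^H(\theta) \le \rho^H(x,b;\theta d) + \mu/2.
\end{equation}
The other points counted by $D_p^H(\beta)$ lie at scales $j$ in the set $\mathcal{J} = \{ j : \theta d/2 < 2^j \le \beta d\}$. These scales satisfy $|j - i| \le k_0$, where $k_0$ depends only on $\beta$ and $\mu$.

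Let $\theta' > 0$ be small in terms of $k_0$ and $\mu$, and define
$$G_j = \big\{ |m_j^{4H} - m_j^{H^2}| + |m_j^{H/3} - m_j^{H^2}| > \theta' \big\}, \qquad G_i^* = \bigcup_{|j-i| \le k_0} G_j.$$
By Chebyshev's inequality and Lemma~\ref{frozen}, $\Lim \langle \sum_i |G_i^*| \rangle = 0$.

Suppose that $b \notin G_i^*$ and that there is some $b' \in I(p) \setminus G_i^*$. Since $|b - b'| \le 2H/d$, we have $|m_j^{H^2}(b) - m_j^{H^2}(b')| \lesssim \beta/H$ for $j \in \mathcal{J}$. Thus, for large $H$, \eqref{compare} gives
\begin{align*}
D_p^H(\beta) - D_p^H(\theta) &\lesssim \sum_{j \in \mathcal{J}} m_j^{4H}(b') \le \sum_{j \in \mathcal{J}} \big(m_j^{H/3}(b) + 3\theta'\big) \\
&\lesssim \rho^H(x,b;2\beta d) + k_0\theta'.
\end{align*}
Together with \eqref{inner}, this shows that $b \notin \Bad(p)$ for a suitable absolute $C_1$.

Two cases remain. The pairs with $I(p) \subset G_i^*$ have $\e$-measure at most $\langle \sum_i |G_i^*| \rangle$, and each has $|\Bad(p)| \le 2H/d(p)$. The slopes $b \in G_i^*$ contribute at most $\langle \sum_i \int_{G_i^*} n_i^H \rangle \le 4\langle \sum_i |G_i^*| \rangle$ to the normalized sum. Both contributions tend to zero.
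\end{proof}

\section{The Limiting Profile}
\label{profile}

Restrict the profile $D_p^H$ to $\beta \in 2^{\Z} \cup \{\infty\}$, and regard it as a point of the compact metrizable space $[0,4]^{2^{\Z} \cup \{\infty\}}$. Push $\e$ forward to this space, and let $\e_\infty$ be the weak limit under $\Lim$. We denote the coordinates by $D(\beta)$. They increase with $\beta$ almost everywhere. Set
$$D(0+) = \inf_\beta D(\beta), \qquad M = \sup_{\beta < \infty} D(\beta).$$
We use the portmanteau theorem freely. Lemma~\ref{tails} shows that $D(\infty) = M$ almost everywhere, and then Lemma~\ref{packing} gives
\begin{equation}
\label{integrable}
\int \frac{d\e_\infty}{M} < \infty.
\end{equation}

One should think of $D(0+)$ as the density of the cluster containing $x$, as seen from the scale of the pair $(x,y)$. The following proposition is the main result of the first stage.

\begin{prop}[Many pairs have no inner cluster]
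\label{noinner}
We have $\e_\infty\{D(0+) = 0\} > 0$.
\end{prop}

\begin{proof}
Put $C_2 = 2C_1 + 1$. By \eqref{integrable}, we can fix $\kappa > 0$ such that
$$2C_2\int_{\{M \le C_2\kappa\}} \frac{d\e_\infty}{M} \le \frac\eps4.$$
Let $\mu \le \kappa/2$ be small in terms of $\eps$, and define
$$g(r) = \frac{\one\{r \le C_2\kappa\}}{\max(r,\mu)}.$$
This function is bounded and upper semicontinuous. By the reverse Fatou lemma, there is a dyadic $\beta \ge 1$ with
\begin{equation}
\label{choice}
2C_2\int g(D(\beta))\, d\e_\infty \le \frac\eps2.
\end{equation}

Fix $|b| \le 1$, and cover the square by $O(L/H)$ bands of slope $b$ and height $H$. The bands with fewer than $\mu H + 1$ points contain $O(\mu L + L/H)$ points in total. So at least $\eps L/2$ points $x$ satisfy $\rho^H(x,b;\infty) \ge \mu$.

Fix such an $x$. Abbreviate $\rho(R) = \rho^H(x,b;R)$, and call $y$ a \textit{neighbor} if $y \ne x$ and $v_b(x,y) \le H$. Let $R_0$ be the least $R$ with $\rho(R) \ge \mu$. Put $J = \lceil \log_2(\kappa/\mu) \rceil$ and $\sigma = (2\beta)^J$, and fix a dyadic $\beta' < \min(1/\sigma, \mu/4)$.

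\smallskip
{\bf Case 1:} $\rho(\sigma R_0) > \kappa$. At least $\kappa H/2$ neighbors satisfy $R_0 \le d(x,y) \le \sigma R_0$. For each of them $\beta' d(x,y) < R_0$, so \eqref{stable} gives $D_{(x,y)}^H(\beta') \le 2\mu$ when $H$ is large.

\smallskip
{\bf Case 2:} $\rho(\sigma R_0) \le \kappa$. Since $2^J\mu \ge \kappa$, the density cannot more than double at each of the $J$ steps from $R_0$ to $\sigma R_0$. Hence there is an $R$ with
$$\rho(R) \ge \mu, \qquad \rho(2\beta R) \le \min(2\rho(R), \kappa).$$
There are $H\rho(R)$ neighbors with $d(x,y) \le R$. If $y$ is one of them and $b \notin \Bad(x,y)$, then $D_{(x,y)}^H(\beta) \le C_2\min(\rho(R),\kappa)$. It follows that $g(D_{(x,y)}^H(\beta)) \ge 1/(C_2\rho(R))$.

\smallskip
In both cases, summing over the neighbors $y$ and writing $p = (x,y)$, we have
$$1 \le \frac1H\sum_y \Big[ \frac2\kappa \one\{D_p^H(\beta') \le 2\mu\} + C_2\, g(D_p^H(\beta)) + \frac1\mu \one\{b \in \Bad(p)\} \Big].$$
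Sum over $x$, integrate over $|b| \le 1$, and divide by $L$. Each pair that occurs has $|s(p)| \le 2$, and it occurs for a set of slopes of measure at most $2H/d(p)$. We apply $\Lim$ and use Lemma~\ref{rotate} to get
$$\eps \le \frac4\kappa\, \e_\infty\{D(\beta') \le 2\mu\} + 2C_2\int g(D(\beta))\, d\e_\infty.$$
By \eqref{choice}, $\e_\infty\{D(0+) \le 2\mu\} \ge \kappa\eps/8$. As $\kappa$ does not depend on $\mu$, we may let $\mu \to 0$.
\end{proof}

\section{Diffuse Configurations}
\label{diffuse}

This section is independent of Sections~\ref{pairs}--\ref{profile}.

\begin{defn}[Diffuse sequences]
\label{diffdef}
Let $H = H_n \to \infty$, and let $Q = Q_n \subset [0,H]^2$ have distinct abscissae. The sequence is {\bf diffuse} if for every $\eta > 0$ there is an $A \ge 1$ with the following property. For all large $n$ and all $x \in Q$, the set $Q_A(x) = \{ z \in Q \setminus \{x\} : d(x,z) \le H/A \}$ satisfies
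\begin{enumerate}
\item[(i)] $\#Q_A(x) \le \eta H$;
\item[(ii)] $|u_z - u_x| \ge 1/\eta$ for all $z \in Q_A(x)$;
\item[(iii)] $\sum \{ 1/d(x,z) : z \in Q_A(x),\ |s(x,z)| \le S \} \le \eta S$ for all $S > 0$.
\end{enumerate}
\end{defn}

By (ii), the minimal distance in a diffuse sequence tends to infinity.

\begin{prop}[Diffuse admissible sets are sparse]
\label{nodiffuse}
There is no diffuse sequence of admissible sets with $\#Q \ge cH$ for a fixed $c > 0$.
\end{prop}

Suppose that such a sequence exists. Let $X$ and $Z$ consist of the $\lfloor \#Q/3 \rfloor$ leftmost and rightmost points of $Q$, respectively, so that $\#X, \#Z \ge cH/4$. By (i) with $\eta = c/4$, there is an $A_0 \ge 1$ such that
\begin{equation}
\label{gap}
d(x,z) \ge H/A_0 \quad \text{and} \quad |s(x,z)| \le A_0 \qquad \text{for } x \in X,\ z \in Z.
\end{equation}
In this section, implicit constants may depend on $c$ and $A_0$, but on nothing else. We will choose a large constant $K$, then a constant $A$ depending on $K$, and set $G = 8KA$. The index $n$ is large in terms of all of these.

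Put $B = A_0 + 2$ and $c_1 = c/(32(A_0+1))$. Identify the line $u = a + bt$ with the point $\ell = (a,b)$, and let
$$Z_h(\ell) = \frac{1}{2h}\#\{ z \in Z : |u_z - a - bt_z| \le h \}.$$
We will estimate, from above and from below, the measure of
$$W_h = \{ \ell = (a,b) : |b| \le B,\ Z_h(\ell) = 0,\ Z_G(\ell) \ge c_1/2 \}.$$

\subsection{Counting empty bands}

\begin{lem}[Few bands are empty]
\label{variance}
For $1 \le h \le G$, we have $|W_h| \lesssim H/h$.
\end{lem}

\begin{proof}
Let $\psi = (2h)^{-1}\one_{[-h,h]} - (2G)^{-1}\one_{[-G,G]}$ and $\Psi = \psi * \psi$. Then $\Psi$ is supported in $[-2G,2G]$, $\int\Psi = 0$, $\|\Psi\|_1 \le 4$ and $\Psi(0) \le 1/(2h)$. We have
$$\int_{-B}^B\int_\R (Z_h - Z_G)^2\, da\, db = \sum_{z,z' \in Z}\int_{-B}^B \Psi\big(u_{z'} - u_z - b(t_{z'} - t_z)\big)\, db.$$
The diagonal terms contribute $O(H/h)$, since $\#Z \le H + 2$.

Because $\int\Psi = 0$, a term with $z' \ne z$ vanishes unless $v_B(z,z') \le 2G$ or $v_{-B}(z,z') \le 2G$. By Lemma~\ref{basic}(a), this leaves $O(G)$ points $z'$ for each $z$. Each of these terms is at most $4/d(z,z')$ in absolute value, which tends to zero because the minimal distance tends to infinity. So the off-diagonal terms contribute $o(H)$, uniformly in $h$. The lemma follows from Chebyshev's inequality.
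\end{proof}

\subsection{Producing close pairs}

\begin{lem}[Many close pairs]
\label{close}
There is a constant $C_0$, depending only on $c$ and $A_0$, with the following property. For every $K \ge C_0$ there are a constant $A$ and a family $\mathcal{P}$ of ordered pairs in $X$ such that
\begin{equation}
\label{manypairs}
\sum_{p \in \mathcal{P}} \frac{1}{d(p)} \gtrsim \frac HK,
\end{equation}
and each $p = (x,y) \in \mathcal{P}$ satisfies the following:
\begin{enumerate}
\item[(a)] $H/A < d(p) \le C_0H/K$ and $|s(p)| \le A_0 + 3/2$;
\item[(b)] no $z \in X \setminus \{x\}$ has both $d(x,z) \le d(p)/2$ and $v_{s(p)}(x,z) \le K$;
\item[(c)] at least $c_1G$ points $z \in Z$ have $v_{s(p)}(x,z) \le G/2$.
\end{enumerate}
\end{lem}

\begin{proof}
We measure sets of $(x,b) \in X \times [-A_0-1, A_0+1]$ with the product of counting measure and Lebesgue measure. For $x \in X$, \eqref{gap} gives
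$$\int_{|b| \le A_0+1} \#\{ z \in Z : v_b(x,z) \le G/4 \}\, db = \sum_{z \in Z}\frac{G}{2d(x,z)} \ge \frac{cG}{8}.$$
The integrand is at most $G$. So the set $\Omega$ of $(x,b)$ for which it is at least $c_1G$ has measure at least $c\,\#X/16$. We remove two parts of $\Omega$.

First, remove $(x,b)$ if there is no other $y \in X$ with $v_b(x,y) \le K$ and $d(x,y) \le C_0H/K$. For fixed $b$, the square is covered by $O(H/C_0)$ parallelograms of slope $b$, height $K$ and horizontal length $C_0H/K$. Each contains at most one removed point. If $C_0$ is large, then the removed set has measure at most $c\,\#X/64$.

Second, remove $(x,b)$ if some $z \in Q_A(x)$ has $v_b(x,z) \le 2K$. Since the minimal distance tends to infinity, such a $z$ has $|s(x,z)| \le B$. It accounts for an interval of slopes of length $4K/d(x,z)$. By (iii), we can choose $A$ so that this set also has measure at most $c\,\#X/64$.

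What remains has measure $\gtrsim H$. For each remaining $(x,b)$, choose $y \in X \setminus \{x\}$ with $v_b(x,y) \le 2K$ and $d(x,y)$ minimal. Let $\mathcal{P}$ be the family of pairs $p = (x,y)$ obtained in this way. Each arises from a set of slopes of measure at most $4K/d(p)$, which proves \eqref{manypairs}.

We have $|s(p) - b| \le 2K/d(p) \le 2KA/H$. This gives (a), and also (c) because $2KA = G/4$. Finally, a point $z$ violating (b) would have $v_b(x,z) \le 2K$, contrary to the choice of $y$.
\end{proof}

\subsection{Close pairs generate empty bands}

For dyadic $D$, let $\mathcal{P}_D$ consist of the pairs in $\mathcal{P}$ with $D \le d(p) < 2D$.

\begin{lem}[Close pairs are scarce]
\label{scarce}
If $K$ is large, then $\#\mathcal{P}_D \lesssim (\log K)^{-1/3}D^2$.
\end{lem}

\begin{proof}
Assume that $\mathcal{P}_D \ne \emptyset$, and put $h = H/(8A_0D)$. By Lemma~\ref{close}(a), $K \lesssim h \le A/4$. In particular, $1 \le h \le G/2$ when $K$ is large. For $p = (x,y) \in \mathcal{P}_D$, let
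$$U_p = \Big\{ (a,b) : |a + bt_x - u_x| \le \frac h2,\ |b - s(p)| \le \frac{h}{2H} \Big\}.$$
Then $|U_p| = h^2/H$, and every line in $U_p$ stays within vertical distance $h$ of the line $xy$ over $[0,H]$.

By Lemma~\ref{basic}(b) and \eqref{gap}, each $z \in Z$ satisfies $v_{s(p)}(x,z) > d(x,z)/d(p) \ge 4h$. Hence $Z_h = 0$ on $U_p$. By Lemma~\ref{close}(c), $Z_G \ge c_1/2$ on $U_p$. Thus $U_p \subset W_h$.

It remains to bound the overlap of the sets $U_p$. Fix $\ell = (a,b)$. If $\ell \in U_p$, then $|b - s(p)| \le 1/(16D)$, so $b \in I(p)$. By Lemma~\ref{basic}(b), these pairs have distinct first points. The first points lie in a band of slope $b$ and height $h$, which we cover by $O(h/K)$ bands of height $K/2$. Suppose that one of these bands contains $m$ first points, so that $m \le K$.

Let $x, x'$ be two of them, and let $p$ be the pair starting at $x$. If $d(x,x') \le D/2$, then $v_{s(p)}(x,x') \le K/2 + 1/4 \le K$, which contradicts Lemma~\ref{close}(b). Combining this with Lemma~\ref{basic}(c), we find that
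$$D/2 < d(x,x') \le 2D\big(1 + 2v_b(x,x')\big).$$
Apply the map $(t,u) \mapsto (2t/D, u - bt)$, and order the $m$ points by their second coordinate. They form an admissible set with $1$-separated abscissae, and the path through them has length at most $4m + 5K \le 9K$. Lemma~\ref{path} gives $\log m \lesssim (K/m)^3$. Hence $m \lesssim K(\log K)^{-1/3}$, as this bound is trivial when $m \le \sqrt K$.

Each line therefore belongs to $O(h(\log K)^{-1/3})$ of the sets $U_p$. By Lemma~\ref{variance},
$$\#\mathcal{P}_D \cdot \frac{h^2}{H} \lesssim \frac{h}{(\log K)^{1/3}}\,|W_h| \lesssim \frac{H}{(\log K)^{1/3}}.$$
Since $H/h = 8A_0D$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nodiffuse}]
Summing Lemma~\ref{scarce} over dyadic $D \le C_0H/K$, we obtain
$$\sum_{p \in \mathcal{P}}\frac{1}{d(p)} \lesssim \frac{1}{(\log K)^{1/3}}\cdot\frac HK.$$
This contradicts \eqref{manypairs} when $K$ is large.
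\end{proof}

\section{Completion of the Proof}
\label{conclusion}

Suppose that Theorem~\ref{main} is false, and return to the sets $P$ of Lemma~\ref{sep}. We will construct a sequence that contradicts Proposition~\ref{nodiffuse}.

\smallskip
{\bf Step 1: Good pairs.} By Proposition~\ref{noinner}, there is a $c > 0$ with $\e_\infty\{D(0+) = 0\} = 5c$. Let $c' > 0$ be a small absolute multiple of $c$, to be fixed in Step 2. Let $\mu_k = \mu_0 4^{-k}$, where $\mu_0$ is small in terms of $c$.

Since $D(\infty) = M$ almost everywhere, we can choose dyadic numbers $\beta \ge 1$ and $\beta_k \le 1$ such that the conditions
\begin{equation}
\label{good}
D(\infty) - D(\beta) < c'/2, \qquad D(\beta_k) < \mu_k \quad (1 \le k \le n)
\end{equation}
hold on a set of $\e_\infty$-measure at least $3c$, for every $n$. This set is open. So for each $n$ we can choose $H \ge n$, and then $N$ large, such that the pairs whose profiles satisfy \eqref{good} have $\e$-measure at least $2c$. Call these pairs \textit{good}.

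\smallskip
{\bf Step 2: Choosing a band.} The set of $(x,b)$ such that $b \in I(p)$ for a good pair $p = (x,y)$ has measure at least $2cL$, where we again use counting measure in $x$.

Let $\Lambda_k(x)$ be the union of the intervals $I(q)$ over all $(H/2, 2\mu_k)$-light pairs $q = (x,z)$. By Lemma~\ref{light}, $|\Lambda_k(x)| \le 16\mu_k$. By the Hardy--Littlewood maximal inequality, the condition
\begin{equation}
\label{maximal}
|\Lambda_k(x) \cap [b-S, b+S]| \le 2S\sqrt{\mu_k} \qquad \text{for all } S > 0 \text{ and } k \le n
\end{equation}
fails only on a set of $(x,b)$ of measure $O(L\sum_k\sqrt{\mu_k})$. This is at most $cL$ if $\mu_0$ is small.

Hence there is a slope $|b| \le 5/2$ for which at least $cL/5$ points $x$ satisfy \eqref{maximal} and have a good pair $p_x = (x,y)$ with $b \in I(p_x)$. Cover the square by $O(L/H)$ bands of slope $b$ and height $H/4$. One of them contains at least $c'H$ of these points, and this fixes $c'$.

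\smallskip
{\bf Step 3: Choosing a box.} Among the selected points in this band, let $x_0$ minimize $d(p_x)$, and put $d_0 = d(p_{x_0})$. By \eqref{sameband} and the first condition in \eqref{good}, all but $c'H/2$ of the selected points lie within horizontal distance $\beta d_0$ of $x_0$. Let $Q$ be the set of those that do. Then $\#Q \ge c'H/2$.

Fix $k \le n$ and $x \in Q$. Consider the points $z \in Q \setminus \{x\}$ with $d(x,z) \le \beta_kd_0$. Since $d_0 \le d(p_x)$, they satisfy
$$v_{s(p_x)}(x,z) \le H/4 + 1/2 \le H/2.$$
They are counted by $D_{p_x}^H(\beta_k)$, so there are at most $\mu_kH$ of them.

For such a $z$, put $q = (x,z)$. Every point counted by $D_q^{H/2}(1)$ is within vertical distance $H$ of the line of $p_x$, and so is counted by $D_{p_x}^H(\beta_k)$. Also $|s(q)| \le 3$, by the separation of $P$. Thus $q$ is $(H/2, 2\mu_k)$-light, and
\begin{equation}
\label{contained}
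I(x,z) \subset \Lambda_k(x).
\end{equation}

\smallskip
{\bf Step 4: Rescaling.} Shear so that $b$ becomes $0$, dilate horizontally by the factor $H/(2\beta d_0)$, and translate. This maps $Q$ to an admissible subset of $[0,H]^2$. Slopes and the intervals $I(x,z)$ are transformed by one affine map, so \eqref{maximal} and \eqref{contained} persist with $b = 0$.

We now work in the new coordinates and check Definition~\ref{diffdef} with $A = 2\beta/\beta_k$. The set $Q_A(x)$ consists of the points considered in Step 3, so $\#Q_A(x) \le \mu_kH$.

For $z \in Q_A(x)$, the interval $I(x,z)$ has length $1/d(x,z)$ and lies in $[-S,S]$ with $S = (|u_z - u_x| + 1/2)/d(x,z)$. So \eqref{maximal} and \eqref{contained} give
$$|u_z - u_x| + \frac12 \ge \frac{1}{2\sqrt{\mu_k}}.$$
In particular, $|u_z - u_x| \ge 1/2$. It follows that $I(x,z) \subset [-2S,2S]$ whenever $|s(x,z)| \le S$. These intervals are disjoint, and therefore
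$$\sum\{ 1/d(x,z) : z \in Q_A(x),\ |s(x,z)| \le S \} \le 4S\sqrt{\mu_k} \qquad \text{for all } S > 0.$$

Given $\eta > 0$, choose $k$ large. The last three bounds then give (i), (ii) and (iii) for all $n \ge k$. We have produced a diffuse sequence of admissible sets with $\#Q \ge c'H/2$. This contradicts Proposition~\ref{nodiffuse}, and Theorem~\ref{main} is proved. \qed

\end{document}
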